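\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mis}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cmax}{c_{\max}}
\DeclareMathOperator{\Cov}{Cov}
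\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\tr}{tr}

\title{Maximum independent sets on locally randomized graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the independence ratio of the random $d$-regular graph is attained by graphs of arbitrary large-scale structure which have only a bounded amount of randomness per edge. Divide the half-edges of $n$ vertices of degree $d\ge3$ in any way into classes of size at least $D$, and match at random within each class. The resulting independence ratio is that of the random $d$-regular graph, up to an error which vanishes as $D\to\infty$ uniformly in $n$. We also prove a sharp Tur\'an theorem for sparse random graphs: among all choices of small independent edge probabilities with given expected degrees, a disjoint union of Erd\H{o}s--R\'enyi graphs asymptotically minimizes the independence number. For large degrees these bounds are twice what is known for general graphs of large girth. The proof rests on a small perturbation of the free energy under which the M\'ezard--Parisi ansatz holds on every graph.
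\end{abstract}

\maketitle

\section{Introduction}

The \emph{independence number} $\mis(G)$ of a graph $G$ is the size of its largest set of pairwise non-adjacent vertices. On the random $d$-regular graph $G_{n,d}$ it is by now well understood. Bayati--Gamarnik--Tetali \cite{BGT} showed that the \emph{independence ratio} $\mis(G_{n,d})/n$ tends to a constant $\alpha_d$, which equals $(2+o_d(1))(\log d)/d$ by results of Bollob\'as \cite{Bol} and Frieze--{\L}uczak \cite{FrL}. For large $d$, Ding--Sly--Sun \cite{DSS} identified $\alpha_d$ with the one-step replica symmetry breaking prediction. Cs\'oka--Harangi \cite{CH} have recently extended this to the optimal range $d\ge20$, where
\begin{equation}\label{e:1rsb}
\alpha_d=\min_{\lambda>1,\ 0\le q\le1}
\frac{\log[1+(\lambda-1)(1-q)^d]-(d/2)\log[1-(1-1/\lambda)q^2]}{\log\lambda}.
\end{equation}
The Erd\H{o}s--R\'enyi graph $G(n,c/n)$ likewise has a limiting independence ratio $a(c)$, asymptotic to $2(\log c)/c$ for large $c$ \cite{BGT,Fr}.

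Far less is known for graphs which merely look like these at short range. Shearer \cite{She} proved that a triangle-free $d$-regular graph has independence ratio at least $(1-o_d(1))(\log d)/d$, and no better leading constant is known even for arbitrarily large girth. Local algorithms cannot recover the missing factor of two, as was shown by Rahman--Vir\'ag \cite{RV} following Gamarnik--Sudan \cite{GS}. Yet \eqref{e:1rsb} comes from a calculation on the $d$-regular tree, and one would like to know how much of the uniform measure is really needed for it to hold.

In this paper we show that, to any given accuracy, a bounded number of random bits per edge is enough, whatever the global structure of the graph. Take $n$ vertices with $d$ half-edges each. A \emph{scheme} $\cC$ is a partition of the half-edges into \emph{classes}, where some classes may be grouped into pairs of equal size, and each unpaired class has even size. The $d$-regular graph $G_\cC$ is formed by placing, independently, a uniformly random perfect matching on each unpaired class and a uniformly random bijection between the two classes of each pair.

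\begin{Thm}\label{t:regular}
For all $d\ge3$ and $\ep>0$ there exists $D$ such that, for every $n$ and every scheme $\cC$ whose classes have size at least $D$,
\[\mis(G_\cC)\ge(\alpha_d-\ep)n\]
with probability at least $1-\exp\{-\ep^2n/(16d)\}$. If no class is paired, then $\mis(G_\cC)\le(\alpha_d+\ep)n$ holds with at least the same probability.
\end{Thm}

A single class gives $G_{n,d}$. The point of the theorem is that $D$ does not depend on $n$. For example, take \emph{any} $d$-regular graph, split its edges in any way into groups of $D$, then cut the edges of each group and rejoin them at random. If the groups have bounded diameter, every new edge joins two vertices that were close in the original graph. The law of the new graph has entropy $O(n)$, against order $n\log n$ for $G_{n,d}$. Nevertheless its independence ratio is within $\ep$ of $\alpha_d$.

Our second result treats independent edges with arbitrary probabilities.

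\begin{Thm}\label{t:turan}
For all $\ep>0$ there exists $\delta>0$ such that the following holds for every $n$. Let $G$ be a random graph on $n$ vertices whose edges $uv$ appear independently with probabilities $p_{uv}\le\delta$, and let $c_v\equiv\sum_u p_{uv}$. Then
\[\E\,\mis(G)\ge\sum_v a(c_v)-\ep n.\]
\end{Thm}

Disjoint unions of large Erd\H{o}s--R\'enyi graphs show that $a(c)$ cannot be increased at any $c$. The theorem is thus the random counterpart of the Caro--Wei form of Tur\'an's theorem, $\mis(G)\ge\sum_v1/(1+\deg v)$, in which disjoint unions of cliques are extremal. It applies in particular to percolation on any graph of large degree.

\begin{Cor}\label{c:perc}
Fix $c>0$ and take any sequence of simple graphs with maximum degree $\Delta\to\infty$. Retain each edge independently with probability $c/\Delta$. With high probability the resulting graph has independence ratio at least $a(c)-o(1)$. If the original graphs are $\Delta$-regular with least adjacency eigenvalue $-o(\Delta)$, then the independence ratio converges in probability to $a(c)$.
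\end{Cor}

The last assertion assumes nothing about the second largest eigenvalue. It covers, for instance, all regular line graphs of growing degree and all Hamming graphs over a growing alphabet. Bipartite graphs show that some condition on the least eigenvalue is needed. Analogous results hold for the free energy of antiferromagnetic spin systems, and hence for maximum cuts and approximate colorings; see Thm.~\ref{t:free} and Rmk.~\ref{r:color}.

We do not settle whether large girth alone forces an independence ratio of $\alpha_d-o(1)$. Thm.~\ref{t:regular} shows that a counterexample could not survive rewiring within groups of large constant size. Our results concern only the leading order in $n$, and our proof gives no useful estimate of $D$ or $\delta$.

\subsection{Replica symmetry breaking beyond mean field}

The cavity method \cite{MP,ASS} computes a free energy by comparing the effect of a new vertex with the effect of $d/2$ new edges. The M\'ezard--Parisi ansatz states that the spins to which these are attached have a hierarchical law, in which different sites are conditionally independent at each level. Under the ansatz, the interpolation method \cite{FL,PT,LO} bounds the cavity increment from below by the free energy of the random graph. The resulting variational formula was recently proved for classes of models on the Erd\H{o}s--R\'enyi graph by OpenAI \cite{OAI} and Panchenko \cite{Pan,PanPotts}.

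Interpolation alone handles ensembles made of large groups of nearly interchangeable vertices, such as Kac and spatially coupled models \cite{FT,HMU}. It also gives the special case of Thm.~\ref{t:regular} in which $G_\cC$ is a random lift. In our setting no two vertices need be alike: in a scheme, for instance, any two vertices may share at most one class. We therefore have to bound the increment of a single vertex, added to a graph about which we know nothing. The proof has two parts.

The first is the construction of a perturbed free energy $\bF$ for which the ansatz holds \emph{on every graph}, for sites drawn from \emph{any} distribution with small atoms (Propn.~\ref{p:pin}). Each site carries rare switches which turn on random hierarchical fields, and the switches are averaged at many levels with slowly increasing exponents. Weak perturbations with many levels were used by Mourrat \cite{Mou} and in \cite{OAI}. From the latter we also take the idea of working at typical levels, where martingale increments are small. The new step is to apply the pinning lemma of Montanari \cite{Mon} and Raghavendra--Tan \cite{RT} to the switches within each level. This requires no cavity equation, Ghirlanda--Guerra identity, or averaging over the graph.

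The second part removes the vertices one at a time, replacing each by random edges among its possible neighbors. For independent edges this is the classical star--mesh transformation of the matrix of edge probabilities. It preserves all expected degrees, and in a random order it keeps the neighbor distributions spread out. Almost every step then lowers $\bF$ by at least the mean-field value, up to a small error.

\subsection{Notation}

Graphs may have loops and multiple edges, and a vertex with a loop belongs to no independent set. We take $G_{n,d}$ from the configuration model. For a symmetric non-negative matrix $W$ indexed by a finite set $V$, let $G_W$ be the graph on $V$ with $\Poi(W_{uv})$ edges between $u\ne v$ and $\Poi(W_{vv}/2)$ loops at $v$, all independently. A probability measure $\nu$ on a finite set is \emph{$\delta$-spread} if $\max_u\nu(u)\le\delta$. We write $\|\cdot\|$ for the supremum norm and $\succeq$ for the positive semidefinite order. The probability measures on a compact metric space $\cX$ form the compact metric space $\mathcal{P}(\cX)$, with the weak topology.

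\section{Independent sets and vertex elimination}\label{s:elim}

In this section we prove the main theorems from results established in \S\ref{s:pin} and \S\ref{s:interp}. Implied constants may depend on the spin system and on the degree bounds $d$ and $\cmax$.

\subsection{Antiferromagnetic spin systems}

Fix a finite set $\Sigma$, a weight $w:\Sigma\to(0,\infty)$, and an interaction $\psi(x,y)\equiv1-K(x,y)$, where $K$ is a positive semidefinite matrix with entries in $[0,1)$. For a graph $G=(V,E)$ let
\[H_G(\sigma)\equiv\sum_{v\in V}\log w(\sigma_v)+\sum_{uv\in E}\log\psi(\sigma_u,\sigma_v),
\qquad F(G)\equiv\log\sum_{\sigma\in\Sigma^V}e^{H_G(\sigma)}.\]
Let $\kappa\ge1$ bound both $\|\log\psi\|$ and $|\log\sum_xw(x)|$. The limits
\[\Phi_d\equiv\lim_n n^{-1}\E F(G_{n,d}),\qquad\Phi(c)\equiv\lim_n n^{-1}\E F(G(n,c/n))\]
exist \cite{BGT,Sal} (the required superadditivity is also a consequence of Lem.~\ref{l:mix}). Since an edge changes $F$ by at most $\kappa$, the function $\Phi(c)$ is $(\kappa/2)$-Lipschitz.

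\begin{thm}\label{t:free}
Fix a spin system as above, and let $d\ge3$, $\cmax<\infty$ and $\ep>0$. There exist $D$ and $\delta>0$ such that the following hold for every number $n$ of vertices.
\begin{enumerate}[(a)]
\item If all classes of $\cC$ have size at least $D$, then $\E F(G_\cC)\ge(\Phi_d-\ep)n$. If moreover no class is paired, then $\E F(G_\cC)\le(\Phi_d+\ep)n$.
\item If $W$ has entries at most $\delta$ and row sums $c_v\le\cmax$, then $\E F(G_W)\ge\sum_v\Phi(c_v)-\ep n$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Thms.~\ref{t:regular} and \ref{t:turan} and Cor.~\ref{c:perc}]
Take $\Sigma=\{0,1\}$, $w(x)=e^{\beta x}$ and $K(x,y)=(1-e^{-\beta})xy$. Then $H_G(\sigma)/\beta$ is the number of occupied vertices minus the number of edges they span. Its maximum is $\mis(G)$, so
\begin{equation}\label{e:zero.temp}
\beta\mis(G)\le F(G)\le\beta\mis(G)+n\log2.
\end{equation}
For large $\beta$, Thm.~\ref{t:free}(a) gives the bounds of Thm.~\ref{t:regular} in expectation, with $\ep/2$ in place of $\ep$. Switching two edges changes $\mis$ by at most $2$, so Azuma's inequality for the $nd/2$ edge exposures completes the proof of Thm.~\ref{t:regular}.

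For Thm.~\ref{t:turan}, choose $\cmax$ with $a(\cmax)\le\ep$ and delete the vertices with $c_v>\cmax$. As $a$ is non-increasing, this lowers $\sum_va(c_v)$ by at most $\ep n$. Let $W\equiv(p_{uv})$ on the remaining vertices. Since $p-p^2\le1-e^{-p}\le p$, the remaining graph can be obtained from the simple graph underlying $G_W$ by adding at most $\cmax\delta n$ edges in expectation. The theorem now follows from Thm.~\ref{t:free}(b) and \eqref{e:zero.temp}, after adjusting $\ep$.

In Cor.~\ref{c:perc}, vertex exposure shows that $\mis/n$ is concentrated about its mean. The lower bound is then immediate from Thm.~\ref{t:turan}. The upper bound follows from the same coupling, \eqref{e:zero.temp}, and Lem.~\ref{l:spectral} below, applied with $W$ equal to $c/\Delta$ times the adjacency matrix.
\end{proof}

\begin{rmk}\label{r:color}
Taking $\Sigma=\{1,\dots,k\}$, $w\equiv1$ and $K(x,y)=(1-e^{-\beta})\mathbf{1}\{x=y\}$ with $\beta$ large gives the corresponding results for the least number of monochromatic edges in a $k$-coloring. In particular, if $G(n,c/n)$ is $k$-colorable with high probability, then each percolated graph of Cor.~\ref{c:perc} is with high probability $k$-colorable after deleting $o(n)$ edges.
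\end{rmk}

\subsection{Cavity inequality}

\begin{dfn}\label{d:hat}
For $J\ge1$ let $\cX_{J+1}\equiv\Sigma$ and $\cX_j\equiv\mathcal{P}(\cX_{j+1})$ for $1\le j\le J$. The elements of $\cX\equiv\cX_1$ are called \emph{messages}. Given $\Gamma:\Sigma^r\to\R$, let $\Gamma_{J+1}\equiv\Gamma$ and define $\Gamma_j$ on $(\cX_j)^r$ by
\[\Gamma_j(\mu_1,\dots,\mu_r)\equiv\zeta_j^{-1}\log\int\exp\{\zeta_j\Gamma_{j+1}\}\,d\mu_1\cdots d\mu_r,\qquad\zeta_j\equiv j/J.\]
Write $\widehat\Gamma\equiv\Gamma_1$, and $\widehat\Gamma[\pi_1,\dots,\pi_r]\equiv\int\widehat\Gamma\,d\pi_1\cdots d\pi_r$ for $\pi_i\in\mathcal{P}(\cX)$.
\end{dfn}

Each $\Gamma_j$ is continuous and bounded by $\|\Gamma\|$. The map $\Gamma\mapsto\widehat\Gamma$ is additive on functions of disjoint sets of arguments. For $u\in V^r$ and $\sigma\in\Sigma^V$ write $\Gamma^u(\sigma)\equiv\Gamma(\sigma_{u_1},\dots,\sigma_{u_r})$.

\begin{ppn}\label{p:pin}
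Fix $\ep>0$ and finitely many functions $\Gamma:\Sigma^r\to\R$, where $r$ may vary. There exist $J$, $\delta>0$, and real numbers $\bF(H)$ defined for all finite $V$ and all $H:\Sigma^V\to\R$, with the following properties.
\begin{enumerate}[(a)]
\item $|\bF(H)-\bF(H')|\le\|H-H'\|$, and $\bF(H)=H$ if $V=\emptyset$. If $H'\equiv\log\sum_{\sigma_v}e^H$ is obtained by summing out a site $v$, then $|\bF(H)-\bF(H')|\le\ep$.
\item For every $H$ and every $\delta$-spread measure $\nu$ on $V$ there is a random family of messages $(\mu_u)_{u\in V}$ such that each of the given $\Gamma$ satisfies
\[\sum_{u\in V^r}\nu^{\otimes r}(u)\,\Big|\bF(H+\Gamma^u)-\bF(H)-\E\,\widehat\Gamma(\mu_{u_1},\dots,\mu_{u_r})\Big|\le\ep.\]
\end{enumerate}
\end{ppn}

The proof is given in \S\ref{s:pin}. We shall apply it to the functions
\[\sS_r(x_1,\dots,x_r)\equiv\log\sum_{x\in\Sigma}w(x)\prod_{i=1}^r\psi(x,x_i),\qquad
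\sE_k(x_1,\dots,x_{2k})\equiv\sum_{i=1}^k\log\psi(x_{2i-1},x_{2i}),\]
which describe a new vertex of degree $r$ and $k$ new edges respectively. The following interpolation bounds are proved in \S\ref{s:interp}.

\begin{ppn}\label{p:interp}
For all $J\ge1$, $d\ge3$, $c\ge0$, and $\pi,\pi_1,\dots,\pi_d\in\mathcal{P}(\cX)$,
\begin{align}
\label{e:interp.reg}
\widehat\sS_d[\pi_1,\dots,\pi_d]-\frac12\sum_{i=1}^d\widehat\sE_1[\pi_i,\pi_i]&\ge\Phi_d,\\
\label{e:interp.poi}
\E_{r\sim\Poi(c)}\,\widehat\sS_r[\pi,\dots,\pi]-\frac c2\,\widehat\sE_1[\pi,\pi]&\ge\Phi(c).
\end{align}
\end{ppn}

\begin{cor}\label{c:cavity}
Fix $d\ge3$, $\cmax<\infty$ and $0<\ep<1$. There exist $0<\delta_0\le\ep$ and a function $\bF$ on graphs such that $|\bF(G)-F(G)|\le\ep|V(G)|$, adding an edge or an isolated vertex changes $\bF$ by at most $2\kappa$, and the following hold for every graph $G$. (All random choices are independent.)
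\begin{enumerate}[(a)]
\item Let $\nu_1,\dots,\nu_d$ be $\delta_0$-spread measures on $V(G)$. Form $G^{\mathrm v}$ by adding a new vertex joined to one sample from each $\nu_i$. Form $G^{\mathrm e}$ by adding for each $i$, with probability $1/2$, an edge between two samples from $\nu_i$. Then $\E\,\bF(G^{\mathrm v})-\E\,\bF(G^{\mathrm e})\ge\Phi_d-\ep$.
\item Let $\nu$ be $\delta_0$-spread and $c\le\cmax$. Form $G^{\mathrm v}$ by adding a new vertex joined to $\Poi(c)$ samples from $\nu$. Form $G^{\mathrm e}$ by adding $\Poi(c/2)$ edges with endpoints sampled from $\nu$. Then $\E\,\bF(G^{\mathrm v})-\E\,\bF(G^{\mathrm e})\ge\Phi(c)-\ep$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Propn.~\ref{p:pin} with accuracy $\ep'\le\ep$ to the $\sS_r$ and $\sE_k$ with $r,k\le R$, where $R\ge d$, and put $\bF(G)\equiv\bF(H_G)$. The first two properties follow from Propn.~\ref{p:pin}(a). So does the fact that, within $\ep'$, a new vertex with neighbors $u\in V^r$ has the effect of adding $(\sS_r)^u$ to $H_G$.

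For (a), take the messages associated with $\nu\equiv d^{-1}\sum_i\nu_i$, and let $\pi_i$ be the (random) image of $\nu_i$ under $u\mapsto\mu_u$. Since $\nu_i\le d\nu$, the difference $\E\,\bF(G^{\mathrm v})-\E\,\bF(G^{\mathrm e})$ is within $3d^{2d}\ep'$ of the expectation of the left side of \eqref{e:interp.reg}. Part (b) follows in the same way from \eqref{e:interp.poi}. Here we first choose $R$ so large that the terms with $r>R$ or $k>R$ contribute at most $\ep/2$ in total, which is possible uniformly in $c\le\cmax$ because $\|\sS_r\|\le\kappa(r+1)$ and $\|\sE_k\|\le\kappa k$. We then choose $\ep'$ small.
\end{proof}

\subsection{Elimination for independent edges}

\begin{proof}[Proof of Thm.~\ref{t:free}(b)]
It suffices to obtain an error $O(\ep n)$, for $\ep<1$. By taking disjoint copies we may assume $n\ge1/\delta$. Add $\ep/n$ to every entry of $W$; this changes both $\E F(G_W)$ and $\sum_v\Phi(c_v)$ by $O(\ep n)$. Now $W$ is positive, its row sums lie in $[\ep,\cmax+1]$, and the Markov kernel $P(u,u')\equiv W_{uu'}/c_u$ has entries at most $\delta_1\equiv2\delta/\ep$. Take $\bF$ and $\delta_0$ from Cor.~\ref{c:cavity}, with $\cmax+1$ in place of $\cmax$.

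\medskip\noindent\emph{Star--mesh transformation.}
To eliminate a vertex $v$ from a matrix $W$ indexed by $U$, put $c'\equiv c_v-W_{vv}$ and
\[\nu(u)\equiv W_{vu}/c',\qquad W'_{uu'}\equiv W_{uu'}+c'\nu(u)\nu(u')\qquad(u,u'\in U\setminus\{v\}).\]
(If $U=\{v\}$ then $W'$ is empty.) The row sums of the remaining vertices are unchanged. The Markov kernel $P$ of $W$ is replaced by
\[P(u,u')+P(u,v)P(v,u')/[1-P(v,v)],\]
which is the same chain observed only on $U\setminus\{v\}$.

Let $G\equiv G_W-v$. Apart from loops at $v$, the graphs $G_W$ and $G_{W'}$ have the laws of $G^{\mathrm v}$ and $G^{\mathrm e}$ in Cor.~\ref{c:cavity}(b), with parameters $\nu$ and $c'$. Let $q_v\equiv\max_{u\in U}W_{vu}/c_v$. If $q_v\le\delta_0/2$, then $\nu$ is $\delta_0$-spread and $W_{vv}=O(\ep)$. Otherwise we use only that the increments of $\bF$ are bounded. Altogether
\begin{equation}\label{e:step}
\E\,\bF(G_W)-\E\,\bF(G_{W'})\ge\Phi(c_v)-O(\ep)-O(1)\,\mathbf{1}\{q_v>\delta_0/2\}.
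\end{equation}

\medskip\noindent\emph{Random order.}
Eliminate all the vertices in a uniformly random order. Let $U$ be the set which remains just before $v$ is eliminated, and let $(Z_t)$ be the original chain started from $v$. At that moment $W_{vu}/c_v$ is the probability that the first visit of $(Z_t)_{t\ge1}$ to $U$ occurs at $u$. Every power of $P$ has entries at most $\delta_1$, so for any $T\ge1$,
\[q_v\le T\delta_1+\P(Z_1,\dots,Z_T\notin U\mid U).\]
The vertices $Z_0,\dots,Z_T$ are distinct with probability at least $1-T^2\delta_1$. If they are, then $v$ comes last among them in the order with probability $1/(T+1)$. Taking $T\equiv\lceil\delta_1^{-1/3}\rceil$ gives $\E q_v=O(\delta_1^{1/3})$, so $\P(q_v>\delta_0/2)\le\ep$ for small $\delta$. Summing \eqref{e:step} over $v$ and averaging over the order gives $\E\,\bF(G_W)\ge\sum_v\Phi(c_v)-O(\ep n)$. The result follows since $|\bF-F|\le\ep n$.
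\end{proof}

\subsection{Elimination for regular graphs}

\begin{proof}[Proof of Thm.~\ref{t:free}(a)]
We use Lem.~\ref{l:mix} below, always conditioning on the edges from the other classes. It shows that for two classes of total size $N$, matching them jointly gives an expected free energy at least that from matching each within itself, less $O(N^{2/3})$.

\medskip\noindent\emph{Upper bound.}
Suppose no class is paired, and repeatedly merge the two smallest classes until one is left. When $j$ classes remain, the merged class has size at most $2nd/j$. Therefore
\[\E F(G_\cC)\le\E F(G_{n,d})+\sum_{j\le nd/D}O\big((nd/j)^{2/3}\big)=\E F(G_{n,d})+O(nD^{-1/3}).\]
Since $n\ge D/d$, this is at most $(\Phi_d+\ep)n$ for large $D$.

\medskip\noindent\emph{Lower bound.}
At a cost of $O(nD^{-1/3})$ we may assume that every class is matched within itself, with one half-edge left over if its size is odd. Take $\bF$ and $\delta_0$ from Cor.~\ref{c:cavity}. Give each half-edge $e$ an independent fair coin $b_e\in\{0,1\}$. For a class $C$ and a set $U\subseteq V$ of vertices, let $C_U$ be the set of half-edges of $C$ incident to $U$, and let
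\[M_C(U)\equiv\lfloor(|C|-|C|^{2/3})/2\rfloor-\sum_{e\in C\setminus C_U}b_e.\]
Let $G_U$ be the graph on $U$ formed by placing on each $C_U$ a uniformly random partial matching with $M_C(U)$ edges, or with the nearest feasible number. Then $G_\emptyset$ is empty, and $G_V$ can be obtained from $G_\cC$ by deleting $O(nD^{-1/3})$ edges. The number of \emph{free} (unmatched) half-edges in $C_U$, when $M_C(U)$ is feasible, is
\[f_C(U)\equiv|C_U|-2M_C(U)=|C|^{2/3}+O(1)+\sum_{e\in C\setminus C_U}(2b_e-1).\]

Remove the vertices in any fixed order, and consider the step from $U$ to $U'\equiv U\setminus\{v\}$. Condition on the coins of the vertices already removed. Given which half-edges of $v$ are free and which form loops, $G_U-v$ consists of independent uniform partial matchings of the sets $C_{U'}$. Uniform partial matchings whose sizes differ by $i$ can be coupled to differ in $i$ edges. Hence, whatever the status of the half-edges of $v$, the conditional mean of $\bF(G_U)$ is $\E\,\bF(G_{U'})+O(1)$.

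Call the step \emph{good} if every class $C$ containing a half-edge of $v$ satisfies
\[|C_U|\ge|C|^{5/6}\quad\text{and}\quad\tfrac12|C|^{2/3}\le f_C(U)\le2|C|^{2/3}.\]
For a given $C$, the first condition fails in at most $|C|^{5/6}$ of the steps involving $C$. The second fails in a given step with probability $O(|C|^{-1/3})$, by Chebyshev's inequality. The expected number of steps which are not good is therefore $O(nD^{-1/6})$.

In a good step, with probability $1-O(D^{-1/6})$ all half-edges of $v$ are matched to other vertices. Condition on this event, which changes the mean of $\bF(G_U)$ by $O(D^{-1/6})$, and let $G\equiv G_U-v$. Given $G$, the graph $G_U$ is obtained by joining each half-edge of $v$ to a uniformly random free half-edge of $G$ in the same class. On the other hand, we obtain a graph with the law of $G_{U'}$ by adding to $G$, for each half-edge $e$ of $v$ with $b_e=0$, an edge between two uniformly random free half-edges in the class of $e$. In both cases the sampling is without replacement, and sampling with replacement instead changes the mean of $\bF$ by $O(D^{-2/3})$.

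Let $\nu_i$ be the law of the vertex incident to a uniformly random free half-edge of $G$ in the class of the $i$-th half-edge of $v$. This measure is $2dD^{-2/3}$-spread, so for large $D$, Cor.~\ref{c:cavity}(a) gives
\[\E\,\bF(G_U)-\E\,\bF(G_{U'})\ge\Phi_d-\ep-O(D^{-1/6}).\]
Summing over all steps yields $\E F(G_\cC)\ge n[\Phi_d-2\ep-O(D^{-1/6})]$, which implies the result.
\end{proof}

\section{Nested means}\label{s:nested}

In this section we collect some elementary facts. Let $\cG_0\subseteq\dots\subseteq\cG_r$ be a filtration with $\cG_0$ trivial, and assign to the step $\cG_{i-1}\subseteq\cG_i$ an exponent $m_i\in[0,1]$. For bounded $\cG_r$-measurable $Y$, put
\[Y_r\equiv Y,\qquad Y_{i-1}\equiv m_i^{-1}\log\E[e^{m_iY_i}\mid\cG_{i-1}],\]
to be read as $\E[Y_i\mid\cG_{i-1}]$ if $m_i=0$. We call $Y_i$ the \emph{nested mean of $Y$ at $\cG_i$}, and $Y_0$ simply the \emph{nested mean}.

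Nested means are non-decreasing in $Y$ and in the exponents, and commute with adding constants. They are unchanged if a step is split into two steps with the same exponent. On a product of two filtered spaces they are additive for functions of separate factors. If $\|Y\|,\|Y'\|\le b$, then applying the mean value theorem at each step gives
\begin{equation}\label{e:L1}
\E|Y_i-Y_i'|\le e^{2br}\,\E|Y-Y'|.
\end{equation}
Let $\P^Y$ be the probability measure with density $\prod_i\exp\{m_i(Y_i-Y_{i-1})\}$. It too is unchanged by splitting a step.

\begin{lem}\label{l:nested}
Let $X$ and $Y$ be bounded, with $\|Y\|\le b$.
\begin{enumerate}[(a)]
\item $(X+Y)_i-X_i$ is the nested mean of $Y$ at $\cG_i$ under $\P^X$.
\item Changing each exponent by at most $\tau$, within $[0,1]$, changes $Y_0$ by at most $2b^2e^{2b}\tau$. In particular the bound does not depend on $r$.
\item Writing $d_jY\equiv\E[Y\mid\cG_j]-\E[Y\mid\cG_{j-1}]$, we have for $b\le1$ that
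\[Y_i=\E[Y\mid\cG_i]+\frac12\sum_{j>i}m_j\,\E[(d_jY)^2\mid\cG_i]+O_r(b^3).\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows by backward induction, since under $\P^X$ the $i$-th step has conditional density $\exp\{m_i(X_i-X_{i-1})\}$. Part (c) follows by backward induction from $Y_{j-1}=\E[Y_j\mid\cG_{j-1}]+\frac12m_j\Var(Y_j\mid\cG_{j-1})+O(b^3)$.

For (b) we may assume by continuity that the exponents are positive. Let $\Delta_i\equiv Y_i-Y_{i-1}$. Differentiation gives $\partial Y_0/\partial m_i=m_i^{-1}\E^Y\Delta_i$. Since $\E^Y[e^{-m_i\Delta_i}\mid\cG_{i-1}]=1$ and $|\Delta_i|\le2b$, Taylor's theorem gives
\[0\le\E^Y[\Delta_i\mid\cG_{i-1}]\le\tfrac12m_ie^{2b}\,\E^Y[\Delta_i^2\mid\cG_{i-1}].\]
Thus $Y_i+b$ is a non-negative submartingale under $\P^Y$, and so
\[\sum_i\E^Y\Delta_i^2\le\sum_i\E^Y\big[(Y_i+b)^2-(Y_{i-1}+b)^2\big]\le4b^2.\]
Hence $\sum_i|\partial Y_0/\partial m_i|\le2b^2e^{2b}$, as required.
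\end{proof}

\section{Hierarchical pinning}\label{s:pin}

In this section we prove Propn.~\ref{p:pin}. There are three integer parameters $J$, $M$ and $N$, which will be taken large in that order. We put $L\equiv JM+1$, and $m_\ell\equiv\ell/L$ for $1\le\ell\le L$.

\subsection{Perturbed free energy}

A \emph{probe of level $\ell$} is a rational-valued function $\phi(x;y_{\ell+1},\dots,y_L)$ of a spin $x\in\Sigma$ and of independent random variables $y_k$, each taking finitely many integer values with rational probabilities. A probe of level $L$ is a function of $x$ alone, and a probe of level $k$ is also a probe of every level $\ell<k$. Let $(k_a,\phi_a)_{a\ge1}$ list all pairs in which $1\le k_a<L$ and $\phi_a$ is a probe of level $k_a$. Choose $0<\eta\le1/2$ with
\[\eta\sum_{a\le N}e^{\|\phi_a\|}\le1/N.\]

Given $V$, take the following independent random variables: a uniform $\sigma\in\Sigma^V$, and for each $u\in V$ and $a\le N$ a \emph{switch} $s_{u,a}\sim\mathrm{Bernoulli}(\eta)$ and a copy $y_{u,a}=(y_{u,a,k})_{k>k_a}$ of the variables of $\phi_a$. Assign $s_{u,a}$ to level $k_a$, assign $y_{u,a,k}$ to level $k$, and assign $\sigma$ to level $L$. Let $\cF_\ell$ be generated by the variables of levels at most $\ell$, and give the step $\cF_{\ell-1}\subseteq\cF_\ell$ the exponent $m_\ell$. We define $\bF(H)$ to be the nested mean of
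\[X\equiv|V|\log|\Sigma|+H(\sigma)+\sum_{u\in V}\sum_{a\le N}s_{u,a}\,\phi_a(\sigma_u;y_{u,a}).\]
Comparing with the cases where all exponents are $0$ or all are $1$, we see that for each $u$,
\begin{equation}\label{e:cost}
\text{the nested means of }\pm\sum_{a\le N}s_{u,a}\|\phi_a\|\text{ lie in }[-1/N,1/N].
\end{equation}
By monotonicity and additivity, deleting from $X$ the probes at a site $v$ therefore changes the nested mean by at most $1/N$. After this deletion, the nested mean is $\bF(\log\sum_{\sigma_v}e^H)$, because $m_L=1$. This proves Propn.~\ref{p:pin}(a) for $N\ge1/\ep$, its other assertions being clear.

\subsection{Pinning the switches}

Choose $\delta>0$ so small that
\begin{equation}\label{e:delta}
\eta^{-4}(N\sqrt\delta)^{1/2}\le1/N.
\end{equation}
Fix $H$ and a $\delta$-spread measure $\nu$. \emph{For the rest of this section probabilities are taken under $\P^X$}, except that nested means of $X$ and its modifications still refer to the product measure. We write $o(1)$ for a quantity which tends to zero as $N\to\infty$, uniformly in $V$, $H$ and $\nu$, while $L$ and any probes or observables under discussion stay fixed.

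For $\ell<L$ let $s_u$ be the vector of level-$\ell$ switches at $u$. Let $u,u_1,u_2,\dots$ be independent samples from $\nu$, and let $T\equiv\lfloor\delta^{-1/2}\rfloor$. The chain rule for mutual information gives
\[\sum_{j=0}^TI(s_u;s_{u_{j+1}}\mid\cF_{\ell-1},s_{u_1},\dots,s_{u_j})\le N\log2.\]
Averaging over the samples, we find a set $A_\ell$ of at most $T$ sites such that
\begin{equation}\label{e:pinning}
\sum_{u,u'}\nu(u)\nu(u')\,I(s_u;s_{u'}\mid\cS_\ell)\le N\sqrt\delta,
\end{equation}
where $\cS_\ell$ is generated by $\cF_{\ell-1}$ and $(s_u)_{u\in A_\ell}$. (This is the pinning lemma of \cite{Mon,RT}.) Put $\cS_L\equiv\cF_L$. We split each step as $\cF_{\ell-1}\subseteq\cS_\ell\subseteq\cF_\ell$. This affects neither $\bF(H)$ nor $\P^X$, which is why the sets $A_\ell$ are allowed to depend on $H$ and $\nu$. Write $[\,\cdot\,]_\ell$ for the nested mean at $\cS_\ell$ under the product measure.

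For a probe $\phi$ of level $\ell$ let $\phi_u\equiv\phi(\sigma_u;y)$, where $y$ is a fresh copy of its variables. We reveal $y_k$ in the step from $\cS_k$ to $\cF_k$, with exponent $m_k$. Let $\phi'_{u'}$ be formed with a second fresh copy, and define
\begin{align*}
z^\ell_u(\phi)&\equiv\exp\{m_\ell([X+\phi_u]_\ell-[X]_\ell)\},\\
D^\ell_{uu'}(\phi)&\equiv[X+\phi_u+\phi'_{u'}]_\ell-[X+\phi_u]_\ell-[X+\phi'_{u'}]_\ell+[X]_\ell.
\end{align*}
These are $\cS_\ell$-measurable and do not involve the fresh variables. By Lem.~\ref{l:nested}(a) they can be computed from nested means of the probes alone under $\P^X$. We have $|\log z^\ell_u(\phi)|\le\|\phi\|$ and $|D^\ell_{uu'}(\phi)|\le4\|\phi\|$.

\begin{lem}\label{l:add}
For every probe $\phi$ of level $\ell\le L$, $\sum_{u,u'}\nu(u)\nu(u')\,\E|D^\ell_{uu'}(\phi)|=o(1)$.
\end{lem}

\begin{proof}
For $\ell=L$ we have $D^\ell_{uu'}(\phi)=0$. Otherwise $(\ell,\phi)=(k_a,\phi_a)$ for some $a$, and we may assume $N\ge a$. The pairs with $u=u'$ or with a site in $A_\ell$ have total mass at most $\delta+2\sqrt\delta$, so consider distinct $u,u'\notin A_\ell$.

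For $i,j\in\{0,1\}$ let $X^{ij}$ be $X$ with $s_{u,a}$ and $s_{u',a}$ set to $i$ and $j$. These two switches are revealed in the step $\cS_\ell\subseteq\cF_\ell$, so
\[p_{ij}\equiv\P^X(s_{u,a}=i,\ s_{u',a}=j\mid\cS_\ell)=\eta^{i+j}(1-\eta)^{2-i-j}\exp\{m_\ell([X^{ij}]_\ell-[X]_\ell)\}.\]
In particular $p_{ij}\ge\eta^2e^{-2\|\phi\|}$. The variables $y_{u,a}$ and $y_{u',a}$ do not appear in $X^{00}$, so they can play the role of the fresh copies: $[X^{ij}]_\ell=[X^{00}+i\phi_u+j\phi'_{u'}]_\ell$. As in \eqref{e:cost}, this is within $2/N$ of $[X+i\phi_u+j\phi'_{u'}]_\ell$. Therefore
\[|D^\ell_{uu'}(\phi)|\le\frac8N+L\,\Big|\log\frac{p_{11}p_{00}}{p_{10}p_{01}}\Big|
\le\frac8N+L\eta^{-4}e^{4\|\phi\|}\,|p_{11}p_{00}-p_{10}p_{01}|.\]
The last difference is the covariance of the two switches given $\cS_\ell$. By Pinsker's inequality its expected absolute value is at most $I(s_u;s_{u'}\mid\cS_\ell)^{1/2}$. The lemma follows from Jensen's inequality, \eqref{e:pinning} and \eqref{e:delta}.
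\end{proof}

\subsection{Decorrelation of observables}

An \emph{observable} $b$ is a rule which assigns to each $N,V,H,\nu$ (with its chosen sets $A_\ell$) and each site $u$ a random variable $b_u$. We measure observables by the supremum norm over all these data. Let $\cZ_\ell$ be the closed linear span of the observables $z^\ell(\phi)$, for $\phi$ a probe of level $\ell$. Its elements are bounded and $\cS_\ell$-measurable, and $\cZ_L$ contains every function of the spin $\sigma_u$.

\begin{lem}\label{l:decor}
Let $\ell<k$ and $b\in\cZ_k$. Uniformly over random variables $Y$ with $\|Y\|\le1$,
\[\sum_u\nu(u)\,\E|\Cov(b_u,Y\mid\cS_\ell)|=o(1).\]
\end{lem}

\begin{proof}
The conclusion passes to linear combinations and uniform limits, so let $b=z^k(\phi)$. For small rational $\lambda>0$ consider the probe $\phi^\lambda\equiv y_k\phi$ with $y_k\sim\mathrm{Bernoulli}(\lambda)$, regarded as a probe of level $\ell$. Its nested mean at $\cS_k$ under $\P^X$, when placed at $u$, is
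\[Q_u\equiv m_k^{-1}\log(1-\lambda+\lambda b_u)=(\lambda/m_k)(b_u-1)+O(\lambda^2).\]
Here and below the implied constants depend only on $L$ and $\phi$. For two copies placed at $u$ and $u'$, the nested mean at $\cS_k$ is
\[m_k^{-1}\log\Big((1-\lambda)^2+\lambda(1-\lambda)(b_u+b_{u'})+\lambda^2b_ub_{u'}\exp\{m_kD^k_{uu'}(\phi)\}\Big),\]
which is within $|D^k_{uu'}(\phi)|$ of $Q_u+Q_{u'}$.

We now continue the nested means along $\cS_\ell\subseteq\cF_\ell\subseteq\dots\subseteq\cF_{k-1}\subseteq\cS_k$, whose steps have exponents $m_\ell,\dots,m_k$. Write $d_\ell,\dots,d_k$ for the martingale differences of this filtration, and let
\[B_{uu'}\equiv\sum_{j=\ell}^km_j\,\E[d_jb_u\,d_jb_{u'}\mid\cS_\ell].\]
Applying Lem.~\ref{l:nested}(c) to $Q_u$, $Q_{u'}$ and $Q_u+Q_{u'}$, and using \eqref{e:L1}, we obtain
\[\E\big|D^\ell_{uu'}(\phi^\lambda)-(\lambda/m_k)^2B_{uu'}\big|=O\big(\lambda^3+\E|D^k_{uu'}(\phi)|\big).\]
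By Lem.~\ref{l:add} for $\phi$ and $\phi^\lambda$, the sum $\sum_{u,u'}\nu(u)\nu(u')\E|B_{uu'}|$ is $O(\lambda)+o(1)$. Since it does not depend on $\lambda$, it is $o(1)$.

Each term in the definition of $B$ is a positive semidefinite matrix in $(u,u')$, and $m_j\ge1/L$. Hence $LB\succeq(\Cov(b_u,b_{u'}\mid\cS_\ell))_{u,u'}$. Let $\epsilon_u$ be the sign of $\Cov(b_u,Y\mid\cS_\ell)$, which is $\cS_\ell$-measurable. By the Cauchy--Schwarz inequality,
\[\Big(\sum_u\nu(u)|\Cov(b_u,Y\mid\cS_\ell)|\Big)^2\le\Var\Big(\sum_u\nu(u)\epsilon_ub_u\Bigm|\cS_\ell\Big)\le L\sum_{u,u'}\nu(u)\nu(u')|B_{uu'}|,\]
and taking expectations concludes the proof.
\end{proof}

The next lemma shows that the gap between consecutive exponents, however small, produces all nonlinear functions of conditional expectations.

\begin{lem}\label{l:closed}
Let $\ell<k$, let $b^1,\dots,b^r\in\cZ_k$, and let $\Psi:\R^r\to\R$ be continuous. Then
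\[\E\big[\Psi\big(\E[b^1\mid\cF_\ell],\dots,\E[b^r\mid\cF_\ell]\big)\bigm|\cS_\ell\big]\in\cZ_\ell.\]
\end{lem}

\begin{proof}
Suppose first that $k=\ell+1$. Absorbing linear combinations into $\Psi$ and using uniform continuity on bounded sets, we may assume $b^i=z^k(\phi^i)$. Take rational $p_i\ge0$ with $\sum_ip_i\le1$. Let $\phi$ be the probe of level $\ell$ in which $y_k$ selects $\phi^i$ with probability $p_i$, and selects the zero function otherwise. Writing $a^i\equiv\E[b^i\mid\cF_\ell]-1$, the nested mean of this probe at $\cF_\ell$ is $m_k^{-1}\log(1+\sum_ip_ia^i)$. Thus
\[z^\ell(\phi)=\E\Big[\Big(1+\sum_ip_ia^i\Big)^{\theta}\Bigm|\cS_\ell\Big],\qquad\theta\equiv\frac{\ell}{\ell+1}.\]
The $a^i$ are uniformly bounded, so forward difference quotients in $p$ converge uniformly, and all partial derivatives at $p=0$ lie in $\cZ_\ell$. Since $0<\theta<1$, these derivatives are non-zero multiples of the conditional expectations of all the monomials in $a^1,\dots,a^r$. The claim follows by the Weierstrass theorem.

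In particular $\E[b\mid\cS_{k-1}]\in\cZ_{k-1}$ whenever $b\in\cZ_k$. For general $k>\ell$, iterating this allows us to replace $b^i$ by $\E[b^i\mid\cS_{\ell+1}]\in\cZ_{\ell+1}$, which reduces to the first case.
\end{proof}

\subsection{Messages and factorization}

For $1\le j\le J$ choose $\ell_j$ uniformly from $\{(j-1)M+1,\dots,jM\}$, independently of each other and of everything else, and put $\ell_{J+1}\equiv L$. Given these levels, let $\cH_j\equiv\cS_{\ell_j}$ and define $\mu^j_u\in\cX_j$ by
\[\mu^{J+1}_u\equiv\sigma_u,\qquad\mu^j_u\equiv\text{the conditional law of }\mu^{j+1}_u\text{ given }\cH_j.\]
From now on unconditional expectations include the average over the levels.

\begin{lem}\label{l:approx}
Let $1\le j\le J+1$, let $g:\cX_j\to\R$ be continuous, and let $\gamma>0$. For all large $M$ there are observables $b\in\cZ_{\ell_j}$, one for each value of $(\ell_j,\dots,\ell_J)$ and bounded independently of $M$, such that $\E|g(\mu^j_u)-b_u|\le\gamma$ for all $N,V,H,\nu$ and $u$.
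\end{lem}

\begin{proof}
We use backward induction on $j$; for $j=J+1$ take $b_u=g(\sigma_u)$. For $j\le J$, by the Stone--Weierstrass theorem we may assume $g(\mu)=\Psi(\int g_1\,d\mu,\dots,\int g_r\,d\mu)$, with the $g_i$ continuous on $\cX_{j+1}$ and $\Psi$ bounded and Lipschitz. Let $b^i\in\cZ_{\ell_{j+1}}$ approximate $g_i(\mu^{j+1}_u)$ to accuracy $\gamma'$. Then
\[\E\Big|\int g_i\,d\mu^j_u-\E[b^i_u\mid\cS_{\ell_j}]\Big|\le\gamma'.\]
The observable $b^i$ does not depend on $\ell_j$, and the increments $\E[b^i_u\mid\cF_\ell]-\E[b^i_u\mid\cS_\ell]$ are orthogonal for different $\ell$. Averaging over the $M$ values of $\ell_j$ therefore gives
\[\E\big|\E[b^i_u\mid\cF_{\ell_j}]-\E[b^i_u\mid\cS_{\ell_j}]\big|\le\|b^i\|/\sqrt M.\]
Let $b$ be the observable of Lem.~\ref{l:closed} with $\ell=\ell_j$, so that $\|b\|\le\|\Psi\|$. As $g(\mu^j_u)$ is $\cS_{\ell_j}$-measurable, $\E|g(\mu^j_u)-b_u|$ is at most $\mathrm{Lip}(\Psi)\sum_i(\gamma'+\|b^i\|/\sqrt M)$. Take $\gamma'$ small and then $M$ large.
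\end{proof}

\begin{proof}[Proof of Propn.~\ref{p:pin}]
It remains to prove (b), which we do with $\mu_u\equiv\mu^1_u$. Let $\Gamma$ be one of the given functions, and let $u=(u_1,\dots,u_r)$ consist of independent samples from $\nu$.

\medskip\noindent\emph{Rounding the exponents.}
By Lem.~\ref{l:nested}(a), $\bF(H+\Gamma^u)-\bF(H)$ is the nested mean of $\Gamma^u$ under $\P^X$. Change the exponents of all steps before $\cH_1$ to $0$, and those of all steps between $\cH_j$ and $\cH_{j+1}$ to $\zeta_j=j/J$. Each moves by at most $1/J$, so by Lem.~\ref{l:nested}(b) the nested mean changes by at most $2\|\Gamma\|^2e^{2\|\Gamma\|}/J$. Fix $J$ so that this is at most $\ep/2$ for every given $\Gamma$. After merging steps with equal exponents, the new nested mean is the $\P^X$-expectation of $Y_1$, where
\[Y_{J+1}\equiv\Gamma^u(\sigma),\qquad Y_j\equiv\zeta_j^{-1}\log\E[\exp\{\zeta_jY_{j+1}\}\mid\cH_j].\]

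\medskip\noindent\emph{Conditional independence.}
Write $Y\approx Y'$ if $\E|Y-Y'|$, averaged also over $u$, tends to zero when first $N\to\infty$ and then $M\to\infty$, uniformly in $V$, $H$ and $\nu$. Let $g_1,\dots,g_r$ be continuous on $\cX_{j+1}$, and fix $i$. Approximate $g_i(\mu^{j+1}_{u_i})$ by Lem.~\ref{l:approx}. Then fix the levels and the sites other than $u_i$, and apply Lem.~\ref{l:decor}; for each $M$ this involves only finitely many observables. We obtain
\[\Cov\Big(g_i(\mu^{j+1}_{u_i}),\ \prod_{h>i}g_h(\mu^{j+1}_{u_h})\Bigm|\cH_j\Big)\approx0.\]
Using this for $i=1,\dots,r$ in turn shows that
\begin{equation}\label{e:factor}
\E\big[g(\mu^{j+1}_{u_1},\dots,\mu^{j+1}_{u_r})\bigm|\cH_j\big]\approx\int g\,d\mu^j_{u_1}\cdots d\mu^j_{u_r}
\end{equation}
for $g=g_1\otimes\dots\otimes g_r$. By the Stone--Weierstrass theorem, \eqref{e:factor} holds for every continuous $g$ on $(\cX_{j+1})^r$.

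\medskip\noindent\emph{Conclusion.}
Apply \eqref{e:factor} to $g=\exp\{\zeta_j\Gamma_{j+1}\}$, which depends on neither $M$ nor $N$. All the $Y_j$ and $\Gamma_j$ are bounded by $\|\Gamma\|$, so backward induction gives $Y_j\approx\Gamma_j(\mu^j_{u_1},\dots,\mu^j_{u_r})$ for every $j$. We may therefore fix $M$, and then $N\ge1/\ep$, so that $\E|Y_1-\widehat\Gamma(\mu_{u_1},\dots,\mu_{u_r})|\le\ep/2$ on average over $u$, for every given $\Gamma$. With $\delta$ as in \eqref{e:delta}, this proves (b).
\end{proof}

\section{Interpolation bounds}\label{s:interp}

In this section we prove Propn.~\ref{p:interp} and the two comparison lemmas used in \S\ref{s:elim}. The arguments are those of the interpolation method \cite{FL,PT,BGT}, in the combinatorial form of Salez \cite{Sal} and Lelarge--Oulamara \cite{LO}. We give them in full because we need arbitrary classes of half-edges and unequal laws $\pi_i$.

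A \emph{dressed graph} is a graph in which some vertices are declared \emph{external}, each being labelled by a message in $\cX$. External vertices carry no weight $w$. Let $\Gamma$ be the logarithm of the partition function, summed over the other spins, as a function of the external spins. We define $F$ to be $\widehat\Gamma$ evaluated at the labels. This extends the earlier definition of $F$, and is additive over disjoint unions.

\begin{lem}\label{l:nsd}
For any dressed graph $G$, the matrix $\Lambda_{uv}\equiv F(G)-F(G+uv)$, indexed by all the vertices, is positive semidefinite with entries in $[0,\kappa]$.
\end{lem}

\begin{proof}
The number $F(G)$ is a nested mean with exponents $\zeta_1\le\dots\le\zeta_J\le1$, where a last step of exponent $1$ sums over the non-external spins. By Lem.~\ref{l:nested}(a), $-\Lambda_{uv}$ is the nested mean of $\log[1-K(\sigma_u,\sigma_v)]$ under a measure not depending on $u,v$. This gives the bounds on the entries.

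Consider the matrices $(1-Q_{uv})$ with $Q$ positive semidefinite and $0\le Q_{uv}<1$. This class contains $(1-K(\sigma_u,\sigma_v))$ and is closed under averaging. By the Schur product theorem it is also closed under entrywise powers $\theta\in(0,1]$, since $1-(1-t)^\theta$ has non-negative Taylor coefficients. As the exponents are non-decreasing, $(\exp\{-\zeta_1\Lambda_{uv}\})$ belongs to the class. The function $-\log(1-t)$ also has non-negative Taylor coefficients, so $\Lambda\succeq0$.
\end{proof}

\begin{lem}\label{l:spectral}
Suppose the $n\times n$ matrix $W$ has all row sums equal to $c$, and $W\succeq-\gamma I$ with $\gamma\ge0$. If $\overline W$ has all entries equal to $c/n$, then $\E F(G_W)\le\E F(G_{\overline W})+\kappa\gamma n/2$.
\end{lem}

\begin{proof}
We have $W-\overline W+\gamma I\succeq0$. Along the segment from $W$ to $\overline W$, the derivative of the expected free energy is $\frac12\E\tr[\Lambda(W-\overline W)]\ge-\frac12\gamma\,\E\tr\Lambda\ge-\kappa\gamma n/2$.
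\end{proof}

Now let $A$ and $B$ be disjoint sets of free half-edges attached to a dressed graph, and let $N\equiv|A|+|B|$. Let $f(a,b,c)$ be the mean of $F$ after adding a uniformly random partial matching with $a$ edges inside $A$, $b$ edges inside $B$, and $c$ edges between them.

\begin{lem}\label{l:mix}
If $(a,b,c)$ is the type of a perfect matching of $A\cup B$, then
\[f(a,b,c)\ge f(\lfloor|A|/2\rfloor,\lfloor|B|/2\rfloor,0)-O(\kappa N^{2/3})\]
with an absolute implied constant. The same lower bound therefore holds for a uniformly random perfect matching of $A\cup B$.
\end{lem}

\begin{proof}
Increasing one coordinate amounts to adding a uniformly random edge of that kind between free half-edges, so $f$ is $\kappa$-Lipschitz in each coordinate. Let $\rho\equiv\lceil N^{2/3}\rceil$, and suppose a type $(a,b,c)$ leaves at least $\rho$ free half-edges in each of $A$ and $B$. Test the matrix $\Lambda$ against the difference of the uniform distributions on these two sets of free half-edges, viewed as measures on vertices. Sampling without replacement costs at most $\kappa/\rho$, so
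\begin{equation}\label{e:convex}
f(a,b,c+1)\ge\tfrac12f(a+1,b,c)+\tfrac12f(a,b+1,c)-\kappa/\rho.
\end{equation}
If the given type has $c\le2\rho$, the Lipschitz bound suffices. Otherwise delete $2\rho$ of the edges between $A$ and $B$. Then use \eqref{e:convex} to convert the others, one at a time, into edges inside $A$ or inside $B$ according to fair coins. The number of free half-edges on each side performs a simple random walk started from $2\rho$, and we stop if it moves by $\rho$. By Kolmogorov's inequality this happens with probability at most $N/\rho^2$. The final type is at distance $O(N)$ from the target if we stopped, and at distance $O(\rho)$ otherwise. The total loss is $O(\kappa[\rho+N/\rho+N^2/\rho^2])=O(\kappa N^{2/3})$.
\end{proof}

\begin{proof}[Proof of Propn.~\ref{p:interp}]
Let $k$ be even. Take $k$ ordinary vertices with $d$ half-edges each, and let $A_i$ consist of the $i$-th half-edge of every vertex. For each $i$ take $k$ external vertices with independent labels from $\pi_i$ and one half-edge each, and let $B_i$ be the set of these half-edges. Matching $A_i$ to $B_i$ for every $i$ gives $k$ disjoint stars. Matching each set within itself gives $k/2$ external edges for each $i$, together with the union $G'_k$ of $d$ independent uniform perfect matchings on $k$ vertices. Applying Lem.~\ref{l:mix} for each $i$ in turn,
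\[k\,\widehat\sS_d[\pi_1,\dots,\pi_d]\ge\E F(G'_k)+\frac k2\sum_{i=1}^d\widehat\sE_1[\pi_i,\pi_i]-O(k^{2/3}).\]
For $d\ge3$, the graph $G'_k$ conditioned to be simple is contiguous to the uniformly random simple $d$-regular graph \cite{Jan,MRRW}. Both $G'_k$ and $G_{k,d}$ are simple with probability bounded away from zero, and in both models $F/k$ is concentrated about its mean by Azuma's inequality. Hence $\E F(G'_k)/k\to\Phi_d$, which proves \eqref{e:interp.reg}.

For \eqref{e:interp.poi}, give the $k$ ordinary vertices independent $\Poi(c)$ numbers of half-edges, forming a single set $A$. Let $B$ consist of the half-edges of $|A|$ external vertices with independent labels from $\pi$. Matching $A$ to $B$ again gives $k$ disjoint stars. Given $|A|$, matching $A$ within itself gives $\lfloor|A|/2\rfloor$ edges with independent uniform endpoints, so this graph has expected free energy $k\Phi(c)+o(k)$. Matching $B$ within itself gives $ck/2+O(1)$ external edges in expectation. Apply Lem.~\ref{l:mix}, divide by $k$, and let $k\to\infty$.
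\end{proof}

\end{document}
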